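\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ts}{\theta^\star}
\newcommand{\hth}{\hat\theta}
\newcommand{\hb}{\hat\beta}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\linspan}{span}

\title{On model selection consistency of convex M-estimators\\ without irrepresentability}
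\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
M-estimators with convex penalties are known to select the correct model only under an irrepresentable condition, which is much stronger than what estimation requires. We show that the condition comes from the choice of loss, and that it can be removed without changing the penalty or giving up convexity. For every seminorm penalty, we give a transformation of convex losses after which restricted strong convexity alone implies model selection consistency. A converse shows that no loss can do essentially better. For Gaussian designs, the sample size needed for model selection is therefore the statistical dimension of the descent cone, the same as for noiseless recovery. For the $\ell_1$, group and nuclear norms we reach this sample size with explicit error bounds, which have the optimal order for isotropic designs. Finally, for every fixed design with bounded sparse eigenvalues, we construct a tractable convex loss whose $\ell_1$-penalized minimizer is sign consistent at the optimal signal strength. Such a guarantee was previously available through nonconvex penalties and multi-stage methods.
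\end{abstract}

\section{Introduction}

A penalty such as the $\ell_1$ norm, total variation or the nuclear norm is asked to do two jobs. It should make estimation possible from few samples, and it should reveal the structure of the parameter: its support, its jumps, its rank. The estimator is
\begin{equation}\label{eq:mest}
\operatorname*{minimize}_{\theta\in\R^p}\ \ell(\theta)+\lambda\rho(\theta),
\end{equation}
with a convex loss $\ell$ and a convex penalty $\rho$. For the first job, restricted strong convexity is enough. For the second, called \emph{model selection consistency}, the usual losses also need an \emph{irrepresentable condition} \citep{ZY06,LST15,VPF18}. This condition can fail for well-conditioned designs, however large the sample. For the fused lasso it can fail when the design is the identity. Its failure is usually blamed on the convex penalty, and it is a principal argument for nonconvex ones \citep{LW17}.

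We show that the loss is responsible. Keeping $\rho$ and keeping \eqref{eq:mest} convex, we obtain the following.
\begin{enumerate}
\item \emph{All penalties.} Any convex loss can be smoothed, in a way determined by $\rho$, so that restricted strong convexity on the descent cone implies model selection consistency (Theorem \ref{thm:main}). No loss gets by with essentially less (Theorem \ref{thm:converse}). In regular minimal exponential families the condition always holds. For Gaussian designs it gives a sharp threshold at the statistical dimension (Corollary \ref{cor:phase}).
\item \emph{Gaussian designs.} For the $\ell_1$, group and nuclear norms, this threshold is attained with explicit bounds in the dual norm (Theorem \ref{thm:gauss}). With an isotropic design, $s$-sparse vectors need about $2s\log(p/s)$ samples, where the lasso needs $2s\log(p-s)$. The rank of a $p_1\times p_2$ matrix is recovered once its nonzero singular values exceed $C\sigma\sqrt{(p_1+p_2)/n}$, whatever the rank.
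\item \emph{Fixed designs.} Under bounds on the sparse eigenvalues alone, a convex $\ell_1$-penalized M-estimator is sign consistent when the nonzero coefficients exceed $C\sigma\sqrt{\log p/n}$ (Theorem \ref{thm:fixed}). Under the same assumption, thresholding the lasso loses a factor $\sqrt s$.
\end{enumerate}

We first review earlier work. Section \ref{sec:smoothing} defines the smoothing, Section \ref{sec:main} contains the general theorem and its converses, and Section \ref{sec:examples} gives examples. Sections \ref{sec:gauss} and \ref{sec:fixed} contain the two high-dimensional theorems. Lemmas are proved in the appendices.

\subsection{Notation}

We write $\norm{\cdot}$ for the Euclidean norm and $h_K(\theta)=\sup_{u\in K}\ip{u}{\theta}$ for the support function of a set $K$. The dual of a norm $\rho$ is $\rho^*$. The letter $g$ denotes a standard Gaussian vector of the appropriate dimension.

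\subsection{Model selection with and without irrepresentability}

For the lasso, \citet{ZY06} and \citet{W09a} showed that irrepresentability is sufficient and nearly necessary for sign consistency. \citet{B08} treated the nuclear norm. \citet{LST15}, whose paper is our starting point, gave a general theory for geometrically decomposable penalties and smooth losses. \citet{VPF18} covered all partly smooth penalties under least squares. When the condition fails, the estimator selects a larger model, which \citet{FGMP19} describe. They also point out the range $2s\log(p/s)<n<2s\log p$, in which noiseless recovery succeeds and selection fails.

There are three known ways around the condition. The first is to use nonconvex penalties or several stages \citep{Z10,Z13,LW17}. These attain the optimal signal strength for sparse vectors, and are built for one kind of structure at a time.

The second is to threshold \citep{MY09,TB22}. The closest result to Theorem \ref{thm:main} is by \citet{GSST23}. For polyhedral penalties and least squares, they show that thresholded estimators recover every accessible pattern at small noise, under a uniqueness assumption. Our estimators in Sections \ref{sec:main} and \ref{sec:gauss} can also be computed as a pilot estimate followed by a shrinkage map. Theorem \ref{thm:main} supplies such a map for every penalty, polyhedral or not, without reference to its family of models, and shows that the result is again of the form \eqref{eq:mest}. The estimator of Section \ref{sec:fixed} works differently.

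The third is to change the loss. \citet{JR15} precondition least squares so that the new design is irrepresentable. This works for designs of full column rank and for some random designs. Like the lava estimator of \citet{CHL17}, it keeps the loss quadratic, so it is still subject to an irrepresentable condition.

We borrow several ideas. The use of barriers is suggested by the fact that interior point methods converge to the relative interior of the optimal face \citep{GY93}. Section \ref{sec:gauss} combines Gordon's inequality, used as in \citet{OTH13}, with conditioning on all but one direction of the design, which is familiar from debiasing \citep{BZ23}. Section \ref{sec:fixed} places a parametric bootstrap bias correction inside the loss. It keeps the problem convex by compensating for the curvature of the subtracted term, in the spirit of \citet{S17}.

\section{Barrier smoothing}\label{sec:smoothing}

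Throughout, $\rho=h_K$, where $K\ne\{0\}$ is compact and convex and $0\in\relint K$. This includes all nonzero seminorms, so some parameters may be unpenalized. A subspace constraint is handled by restricting $\ell$ and $\rho$ to the subspace. For the true parameter $\ts$, put
\[
F=\partial\rho(\ts)=\{u\in K\mid \ip{u}{\ts}=\rho(\ts)\},\qquad \cC=\{\Delta\mid h_F(\Delta)\le0\}.
\]
The directional derivative of $\rho$ at $\ts$ is $h_F$, and we call $\cC$ the \emph{descent cone}. We describe models by the notion of an identifiable set \citep{DL14}.

\begin{definition}\label{def:model}
A set $M$ is a \emph{model} at $\ts$ if $\theta_k\in M$ for all large $k$ whenever $\theta_k\to\ts$, $u_k\in\partial\rho(\theta_k)$, and $u_k$ converges to a point of $\relint F$.
\end{definition}

The definition covers the usual cases.
\begin{enumerate}
\item If $\rho$ is polyhedral, the pattern $\{\theta\mid\partial\rho(\theta)=F\}$ is a model. Indeed, $\partial\rho(\theta)$ is a face of $F$ for $\theta$ near $\ts$, and proper faces miss $\relint F$.
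\item Suppose $\rho=h_A+h_I$ is geometrically decomposable as in \citet{LST15}, with $\ts\perp I$ and $h_A$ differentiable at $\ts$. Then $\linspan(I)^\perp$ is a model, because the component of $u_k$ in $\partial h_I(\theta_k)$ eventually lies in $\relint I$.
\item If $\rho$ is partly smooth at $\ts$ relative to a manifold, that manifold is a model. This is Theorem 5.3 of \citet{HL04}, applied to $\rho$ minus a linear function. For the nuclear norm, the manifold consists of the matrices with the same rank as $\ts$.
\end{enumerate}

Let $U=\linspan K$, and let $\Phi$ be a $\nu$-self-concordant barrier for $K$ in $U$. Every $K$ has one. We use only that $\Phi$ is smooth and strictly convex on $\relint K$, and that for $x\in\relint K$,
\begin{align}
\ip{\nabla\Phi(x)}{y-x}&\le\nu\qquad\text{for all }y\in K,\label{eq:b1}\\
\Phi(y)&\ge\Phi(x)+\ip{\nabla\Phi(x)}{y-x}+\log\frac{a}{a-1}-1,\label{eq:b2}
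\end{align}
where \eqref{eq:b2} holds when $y\in\relint K$, $a>1$ and $x+a(y-x)\notin K$. See Proposition 2.3.2 and Theorem 2.5.1 of \citet{NN94}. For $0<\alpha<1$, the function $\Phi_\alpha(u)=\Phi((1-\alpha)u)$ is a barrier for a slightly enlarged copy of $K$. In particular, it is finite on $K$.

\begin{definition}
The \emph{barrier smoothing} of a convex loss $\ell$ is
\[
\ell^\sharp(\theta)=\inf_{z\in U}\{\ell(\theta+z)+\lambda\psi(z)\},\qquad\text{where }\psi(z)=\sup_u\{\ip{u}{z}-\lambda\Phi_\alpha(u)\}.
\]
\end{definition}

The loss $\ell^\sharp$ is convex. If $\ell$ is a function of the residual $y-X\theta$, so is $\ell^\sharp$. Our estimator is
\begin{equation}\label{eq:est}
\operatorname*{minimize}_{\theta\in\R^p}\ \ell^\sharp(\theta)+\lambda\rho(\theta).
\end{equation}
For common penalties $\psi$ is explicit. If $\rho(\theta)=\norm{D\theta}_1$, we may take $\Phi(u)=\min\{-\sum_j\log(1-v_j^2)\mid D^Tv=u\}$. Then, up to an additive constant,
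\[
\psi(z)=\lambda\sum_j\varphi\Bigl(\frac{(Dz)_j}{(1-\alpha)\lambda}\Bigr),\qquad\varphi(x)=\sqrt{1+x^2}-\log\bigl(1+\sqrt{1+x^2}\bigr).
\]
For the group and nuclear norms, $\varphi$ is applied to the group norms or to the singular values.

To analyze \eqref{eq:est}, we move the smoothing from the loss to the penalty. Let
\begin{equation}\label{eq:rhotilde}
\tilde\rho(\beta)=\max_{u\in K}\{\ip{u}{\beta}-\lambda\Phi_\alpha(u)\},
\end{equation}
let $u(\beta)$ be the maximizer, and put $\cT(\beta)=\beta-\lambda\nabla\Phi_\alpha(u(\beta))$.

\begin{lemma}\label{lem:split}
For every $\beta$, $u(\beta)\in\partial\rho(\cT(\beta))$. If $\ell$ is closed, proper and convex, and the set $B$ of minimizers of $\ell+\lambda\tilde\rho$ is nonempty and bounded, then the set of solutions of \eqref{eq:est} is $\cT(B)$.
\end{lemma}

The next lemma explains the choice of a barrier. On every face of $K$ at once, $\Phi_\alpha$ behaves like a barrier for that face, up to an additive constant.

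\begin{lemma}\label{lem:face}
Fix $u_0\in\relint F$. The following hold with constants that do not depend on $\alpha$.
\begin{enumerate}
\item $\norm{\nabla\Phi_\alpha(u)}\le C_0/\alpha$ for all $u\in K$.
\item For each compact $F'\subset\relint F$, there is $C$ such that $\Phi_\alpha(u)\le\Phi_\alpha(u')+C$ for all $u\in F'$ and $u'\in F$.
\item For each $R$, there is a compact $F_R\subset\relint F$ that contains $\{u\in F\mid\Phi_\alpha(u)\le\Phi_\alpha(u_0)+R\}$ for all sufficiently small $\alpha$.
\end{enumerate}
\end{lemma}

\section{Main results}\label{sec:main}

\subsection{Problem setup}

Let $\ell$ be a closed convex loss that is finite at $\ts$. We make one assumption. In it, $W$ plays the role of the score and $Q$ is a lower bound on the Fisher information.

\begin{assumption}[Restricted strong convexity (RSC)]\label{as:rsc}
There are a vector $W$, a positive semidefinite matrix $Q$ with $\ker Q\cap\cC=\{0\}$, and $r_0>0$, such that
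\[
\ell(\ts+\Delta)\ge\ell(\ts)+\ip{W}{\Delta}+\tfrac12\Delta^TQ\Delta\qquad\text{whenever }\norm{\Delta}\le r_0.
\]
\end{assumption}

The minimum signal strength enters through
\[
\omega(\alpha)=\min\bigl\{1,\ \inf\{\rho(\ts)-\ip{u}{\ts}\mid u\in K,\ \dist(u,F)\ge\alpha\}\bigr\},
\]
which is positive by compactness. If $K$ is semialgebraic, as it is for all the penalties named above, the {\L}ojasiewicz inequality gives $\omega(\alpha)\ge c\alpha^N$ for some $c,N>0$.

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $M$ be a model at $\ts$, and suppose RSC holds. There are $c,C>0$, depending only on $\rho,\Phi,\ts,M,Q$ and $r_0$, with the following property. If $\lambda>0$,
\[
\alpha\le c\qquad\text{and}\qquad C\norm{W}\le\lambda\le c\,\alpha\,\omega(\alpha),
\]
then \eqref{eq:est} has a solution, and every solution $\hth$ is
\begin{enumerate}
\item consistent: $\norm{\hth-\ts}\le C\lambda/\alpha$,
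\item model selection consistent: $\hth\in M$.
\end{enumerate}
\end{theorem}

The theorem is deterministic. For a fixed small $\alpha$ and $\lambda\asymp\norm{W}$, the error is $O(\norm{W})$, so the smoothing does not change the rate of convergence.

\begin{proof}
There are three steps.
\begin{enumerate}
\item For $\beta$ within $O(\lambda)$ of $\ts$, locate $u(\beta)$ near a compact subset of $\relint F$.
\item Show that the minimizers of $\ell+\lambda\tilde\rho$ are within $O(\lambda)$ of $\ts$, uniformly in $\alpha$.
\item Apply Definition \ref{def:model} to $\cT(\beta)$ and its subgradient $u(\beta)$.
\end{enumerate}
Let $d_K$ be the diameter of $K$, and take $u_0$ and $C_0$ from Lemma \ref{lem:face}.

\emph{Step 1.} Fix $R\ge0$. Let $\norm{\beta-\ts}\le R\lambda$, let $u=u(\beta)$, and let $\bar u$ be the point of $F$ nearest to $u$. Comparing $u$ with $u_0$ in \eqref{eq:rhotilde} gives
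\begin{equation}\label{eq:compare}
\bigl[\rho(\ts)-\ip{u}{\ts}\bigr]+\lambda\bigl[\Phi_\alpha(u)-\Phi_\alpha(u_0)\bigr]\le Rd_K\lambda.
\end{equation}
The second bracket is at least $-C_0d_K/\alpha$. Hence the first is at most $\lambda d_K(R+C_0/\alpha)$, which is less than $\omega(\alpha)$ if $c$ is small in terms of $R$. It follows that
\begin{equation}\label{eq:near}
\norm{u-\bar u}<\alpha,\qquad|\Phi_\alpha(u)-\Phi_\alpha(\bar u)|\le C_0.
\end{equation}
The first bracket in \eqref{eq:compare} is nonnegative, so $\Phi_\alpha(\bar u)\le\Phi_\alpha(u_0)+Rd_K+C_0$. For small $c$, Lemma \ref{lem:face} therefore gives $\bar u\in F_{Rd_K+C_0}$.

\emph{Step 2.} The function $h_F$ is positive on the unit sphere of $\ker Q$. By compactness there are $\gamma,C_1>0$ with
\[
h_F(\Delta)+C_1\norm{Q^{1/2}\Delta}\ge3\gamma\norm{\Delta}\qquad\text{for all }\Delta.
\]
Shrinking $F$ slightly toward $u_0$ gives a compact set $F'\subset\relint F$ with $h_{F'}\ge h_F-\gamma\norm{\cdot}$. Step 1 with $R=0$ provides $\bar u\in F$ such that $\tilde\rho(\ts)\le\rho(\ts)-\lambda\Phi_\alpha(\bar u)+C_0\lambda$. So for every $u\in F'$, part 2 of Lemma \ref{lem:face} gives
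\[
\tilde\rho(\ts+\Delta)\ge\rho(\ts)+\ip{u}{\Delta}-\lambda\Phi_\alpha(u)\ge\tilde\rho(\ts)+\ip{u}{\Delta}-C_2\lambda,
\]
where $C_2$ does not depend on $\alpha$. We maximize over $u\in F'$, take $C\ge1/\gamma$, and write $q=\norm{Q^{1/2}\Delta}$. For $\norm{\Delta}\le r_0$,
\begin{align*}
(\ell+\lambda\tilde\rho)(\ts+\Delta)-(\ell+\lambda\tilde\rho)(\ts)&\ge\tfrac12q^2-C_1\lambda q+\gamma\lambda\norm{\Delta}-C_2\lambda^2\\
&\ge\gamma\lambda\norm{\Delta}-(\tfrac12C_1^2+C_2)\lambda^2.
\end{align*}
Set $R=(\frac12C_1^2+C_2+1)/\gamma$, and take $c\le r_0/R$. The right side is positive on the sphere $\norm{\Delta}=R\lambda$. By convexity and closedness, $\ell+\lambda\tilde\rho$ has minimizers, and all of them are within $R\lambda$ of $\ts$.

\emph{Step 3.} By Definition \ref{def:model} and compactness, there is $\delta_0>0$ such that $\theta\in M$ whenever $\norm{\theta-\ts}\le\delta_0$ and $\partial\rho(\theta)$ contains a point within $\delta_0$ of $F_{Rd_K+C_0}$. By Lemma \ref{lem:split}, the solutions of \eqref{eq:est} are the points $\hth=\cT(\hb)$, where $\hb$ is a minimizer from Step 2. Thus
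\[
\norm{\hth-\ts}\le R\lambda+C_0\lambda/\alpha\le(R+C_0)\lambda/\alpha\le(R+C_0)c.
\]
By Step 1, the subgradient $u(\hb)\in\partial\rho(\hth)$ is within $\alpha\le c$ of $F_{Rd_K+C_0}$. For small $c$, both distances are at most $\delta_0$.
\end{proof}

\subsection{Converse results}

In a linear or generalized linear model with design $X$, we have $\ker Q=\ker X$, and RSC asks that $h_F>0$ on $\ker X\setminus\{0\}$. No choice of loss can weaken this to less than $h_F\ge0$. For polyhedral penalties it cannot be weakened at all.

\begin{theorem}\label{thm:converse}
Let $\lambda>0$, and let $\ell$ be any real-valued function that depends on $\theta$ only through $X\theta$. It may be nonconvex and may depend on the data in any way.
\begin{enumerate}
\item If $h_F(\Delta)<0$ for some $\Delta\in\ker X$, then every solution of \eqref{eq:mest} satisfies $\norm{\hth-\ts}\ge c$, where $c>0$ depends only on $\rho$, $X$ and $\ts$.
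\item Let $\rho$ be polyhedral. If the solution set of \eqref{eq:mest} is nonempty and bounded, and each solution has $\partial\rho(\hth)=F$, then $\ker X\cap\cC=\{0\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
In part 1, rescale $\Delta$ so that $\rho(\ts+\Delta)<\rho(\ts)$. Then $\rho(\theta+\Delta)<\rho(\theta)$ for all $\theta$ in a neighborhood of $\ts$, while $\ell(\theta+\Delta)=\ell(\theta)$. No such $\theta$ is a solution.

In part 2, suppose $0\ne\Delta\in\ker X\cap\cC$. The loss is constant on lines parallel to $\Delta$. On such a line through a solution, the solutions therefore form a compact interval. Let $\hth$ be its last point in the direction $\Delta$. Since $\rho$ is polyhedral and $\partial\rho(\hth)=F$, we have $\rho(\hth+a\Delta)=\rho(\hth)+ah_F(\Delta)\le\rho(\hth)$ for small $a>0$. This contradicts the choice of $\hth$.
\end{proof}

The smoothed loss is a function of the residual, but this function depends on the design. The argument of \citet{W09a} shows that it has to.

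\begin{proposition}\label{prop:blind}
Let $y=X\ts+\epsilon$, where the rows of $X$ are independent $N(0,\Sigma)$ vectors, $\Sigma\succ0$, and $\epsilon$ is independent of $X$. Let $\ts$ have support $S$ of size $s\ge1$ and signs $z$ on $S$. Take $\rho=\norm{\cdot}_1$ and $\ell(\theta)=L(y-X\theta)$, with a fixed differentiable convex $L$ and a fixed $\lambda>0$. Let $P$ be the probability that some solution of \eqref{eq:mest} has the signs of $\ts$.
\begin{enumerate}
\item If $|\Sigma_{jS}\Sigma_{SS}^{-1}z|\ge1$ for some $j\notin S$, then $P\le\frac12$.
\item If $\Sigma=I$, $p-s\to\infty$ and $n\le(2-\kappa)s\log(p-s)$ for a fixed $\kappa>0$, then $P\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Such a solution also solves the problem restricted to $S$. The function $L$ is affine between the residuals of any two restricted solutions, so its gradient is the same at all of them. Write this gradient as $\lambda v$; it is a function of $(X_S,\epsilon)$. Correct signs require $X_S^Tv=z$ and $|X_j^Tv|\le1$ for all $j\notin S$. Given $(X_S,\epsilon)$ with $X_S^Tv=z$, the variable $X_j^Tv$ is a nondegenerate Gaussian with mean $\Sigma_{jS}\Sigma_{SS}^{-1}z$. This proves part 1.

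If $\Sigma=I$, these $p-s$ variables are conditionally independent and centered. Their variance is $\norm{v}^2\ge s^2/\norm{X_Sz}^2$, and the right side is distributed as $s/\chi_n^2$. With probability tending to one, it exceeds $1/((2-\kappa/2)\log(p-s))$, and then their maximum exceeds one with probability tending to one.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Exponential families}

Take $n$ independent samples from a regular minimal exponential family with density proportional to $\exp(\ip{\theta}{\phi(x)}-A(\theta))$. Let $\ell(\theta)=A(\theta)-\ip{\theta}{\bar\phi}$, where $\bar\phi$ is the sample mean of $\phi$.

\begin{corollary}\label{cor:exp}
Let $K$ be semialgebraic, $\lambda=n^{-1/2}\log n$ and $\alpha=1/\log n$. For every $\ts$ and every model $M$ at $\ts$, with probability tending to one, \eqref{eq:est} has solutions, and all of them lie in $M$ and within $O(n^{-1/2}\log^2n)$ of $\ts$.
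\end{corollary}

\begin{proof}
On a small ball around $\ts$ we have $\nabla^2A\succeq mI$ for some $m>0$. So RSC holds with $Q=mI$ and $W=\nabla A(\ts)-\bar\phi=O_P(n^{-1/2})$. Also $\alpha\,\omega(\alpha)\ge c(\log n)^{-N-1}$, so Theorem \ref{thm:main} applies.
\end{proof}

This covers Gaussian, discrete and mixed graphical models with no condition on the parameters. By contrast, the penalized maximum likelihood estimator can be inconsistent for the graph on four nodes \citep{M08}, and \citet{LST15} observed it to fail in a mixed graphical model.

\subsection{The phase transition for Gaussian designs}

Consider least squares in the model $y=X\ts+\epsilon$, so that $Q=X^TX/n$ and $W=-X^T\epsilon/n$. Let the rows of $X$ be independent $N(0,\Sigma)$ vectors with $\Sigma\succ0$. The \emph{statistical dimension} $\delta$ of the cone $\Sigma^{1/2}\cC$ is the expected squared length of the projection of $g$ onto it. We use the comparison inequality of \citet{G88}, combined with Gaussian concentration, in the following form.

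\begin{lemma}[Gordon]\label{lem:gordon}
Let $G$ be a matrix of independent standard Gaussians, let $A$ and $B$ be nonempty compact sets of unit vectors, and let $\phi$ be continuous on $A$. For $x>0$, with probability at least $1-e^{-x^2/2}$,
\[
\min_{a\in A}\max_{b\in B}\{b^TGa+\phi(a)\}\ge\E\max_{b\in B}\ip{g}{b}+\E\min_{a\in A}\{\ip{g}{a}+\phi(a)\}-x.
\]
\end{lemma}

\begin{corollary}\label{cor:phase}
Let $\rho(\ts)>0$ and let $M$ be a model at $\ts$. Each of the following holds with probability at least $1-e^{-x^2/2}$ over $X$.
\begin{enumerate}
\item If $\sqrt{n-1}>\sqrt\delta+x$, then for suitable $\alpha$ and $\lambda$ the estimator \eqref{eq:est} lies in $M$ for all sufficiently small $\epsilon\ne0$, with error $O(\norm{\epsilon})$.
\item If $\delta\ge1$ and $\sqrt n<\sqrt{\delta-1}-x$, then all the estimators of Theorem \ref{thm:converse} stay a fixed distance from $\ts$, even when $\epsilon=0$.
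\end{enumerate}
\end{corollary}

\begin{proof}
This is the usual argument for noiseless recovery. Let $Z=X\Sigma^{-1/2}$, let $H$ be the set of unit vectors of $\Sigma^{1/2}\cC$, and let $w=\E\max_{a\in H}\ip{g}{a}$. Then $w^2\le\delta\le w^2+1$ \citep[Proposition 10.2]{ALMT14}. In part 1, Lemma \ref{lem:gordon} gives $\min_{a\in H}\norm{Za}\ge\sqrt{n-1}-w-x>0$. So RSC holds and Theorem \ref{thm:main} applies.

In part 2, Lemma \ref{lem:gordon} gives $\min_{\norm{v}=1}\max_{a\in H}v^TZa\ge w-\sqrt n-x>0$. Suppose $h_F\ge0$ on $\ker X$. By separation, $F$ then contains a vector $X^Tv$, and $v\ne0$ because $0\notin F$. But then $v^TZa\le0$ on $H$, a contradiction. So part 1 of Theorem \ref{thm:converse} applies.
\end{proof}

\section{Sparse and low-rank regression with Gaussian designs}\label{sec:gauss}

\subsection{Problem setup}

The constants in Theorem \ref{thm:main} are not explicit. We now show that, for the three most common penalties, the threshold $\delta$ is reached at the usual noise levels. Let $\theta=(\theta_1,\dots,\theta_J)$ consist of matrices $\theta_j\in\R^{p_j\times q_j}$, and let
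\[
\rho(\theta)=\sum_j\norm{\theta_j}_*,\qquad\rho^*(\theta)=\max_j\norm{\theta_j}_{\rm op}.
\]
Scalar blocks give the $\ell_1$ norm, vector blocks give the group norm, and a single block gives the nuclear norm. Let $y=X\ts+\epsilon$, with $X$ as in Corollary \ref{cor:phase} and $\epsilon\sim N(0,\sigma^2I)$ independent of $X$. Assume $\ts\ne0$ and $\sigma>0$, and put
\begin{gather*}
s=\sum_j\rank(\ts_j),\qquad d=\max_j(p_j+q_j)+\log J,\\
\Gamma=\max_{\rho(\theta)\le1}\rho(\Sigma^{-1}\theta),\qquad w(\lambda)=\E\dist(g,\lambda\Sigma^{-1/2}F).
\end{gather*}
For these penalties a simpler smoothing is enough. Given $\lambda,t>0$ and $0<\tau\le1$, we solve
\begin{equation}\label{eq:gest}
\operatorname*{minimize}_\theta\ L(y-X\theta)+(1+\tau)\lambda\rho(\theta),\qquad L(r)=\min_z\Bigl\{\norm{r-Xz}+\lambda\rho(z)+\frac{\tau\lambda}{2t}\norm{z}^2\Bigr\}.
\end{equation}

\subsection{Sign and rank consistency}

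\begin{theorem}\label{thm:gauss}
Suppose that
\[
\eta:=\sqrt n-w(\lambda)-\tau\lambda\sqrt{\Gamma s}-8\sqrt d>0\qquad\text{and}\qquad t\ge\frac{\sigma}{\eta}\bigl(4\lambda\Gamma+6\sqrt{\Gamma d}\bigr).
\]
With probability at least $1-e^{-2d}$, every solution $\hth$ of \eqref{eq:gest} is
\begin{enumerate}
\item consistent: $\rho^*(\hth-\ts)\le2t$ and $\norm{\hth-\ts}\le2t\sqrt{2s}$,
\item model selection consistent: $\rank(\hth_j)\le\rank(\ts_j)$ for every $j$.
\end{enumerate}
If the nonzero singular values of the blocks of $\ts$ exceed $2t$, the ranks are equal.
\end{theorem}

\begin{proof}
We first move the smoothing to the penalty. We then bound the resulting objective from below, and use that bound to control the error one direction at a time.

Let $\rho_t(\beta)=\min_z\{\rho(\beta-z)+\norm{z}^2/(2t)\}$. The minimum is attained only when $\beta-z=\cT_t(\beta)$, where $\cT_t$ soft thresholds the singular values at $t$. For this $z$, the inequality $\rho(\beta-z)+\rho(z)\ge\rho(\beta)$ is an equality. Hence the solutions of \eqref{eq:gest} are the points $\cT_t(\hb)$, where $\hb$ minimizes
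\[
O(\beta)=\norm{y-X\beta}+f(\beta)-f(\ts),\qquad f=\lambda\rho+\tau\lambda\rho_t.
\]
Every subgradient $u$ of $f$ has $\rho^*(u)\le2\lambda$. Put $x=3\sqrt d$.

\begin{lemma}\label{lem:value}
With probability at least $1-e^{-x^2/2}$, $\min O\ge\sigma(\eta+x)$.
\end{lemma}

\begin{lemma}\label{lem:direction}
Fix $a\ne0$. Outside an event of probability at most $e^{-x^2/2}$, if $\min O\ge\sigma(\eta+x)$, then every minimizer of $O$ satisfies
\[
\ip{a}{\hb-\ts}\le\frac\sigma\eta\bigl(2\lambda\rho(\Sigma^{-1}a)+x\norm{\Sigma^{-1/2}a}\bigr).
\]
\end{lemma}

Let $a$ be a rank-one matrix of unit norm in one block. Then $\rho(\Sigma^{-1}a)\le\Gamma$ and $\norm{\Sigma^{-1/2}a}^2\le\rho^*(a)\rho(\Sigma^{-1}a)\le\Gamma$. So the bound in Lemma \ref{lem:direction} is at most $t/2$. Using $\frac14$-nets of the unit spheres, we can choose at most $9^d$ such $a$ for which $\rho^*(\cdot)\le2\max_a\ip{a}{\cdot}$. Therefore $\rho^*(\hb-\ts)\le t$, except with probability $(9^d+1)e^{-9d/2}\le e^{-2d}$.

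By Weyl's inequality, the singular values of $\hb_j$ and $\ts_j$ differ by at most $t$. This gives the claims on the ranks. The error bounds follow from $\rho^*(\hth-\hb)\le t$, because $\hth-\ts$ has total rank at most $2s$.
\end{proof}

The sample size in Theorem \ref{thm:gauss} is sharp for every covariance, by the next lemma. \citet{FM14} proved a similar bound under a decomposability condition, which $\Sigma^{-1/2}F$ need not satisfy.

\begin{lemma}\label{lem:tuning}
There is $\lambda>0$ with $w(\lambda)\le\sqrt\delta+17$ and $\lambda\le\norm{\Sigma}_{\rm op}^{1/2}(\sqrt\delta+17)/\sqrt s$.
\end{lemma}

Take this $\lambda$, and take $\tau\le1$ with $\tau\lambda\sqrt{\Gamma s}\le1$. For any fixed $\kappa>0$, the condition $n\ge(1+\kappa)\delta+C_\kappa d$ then gives $\eta\ge c_\kappa\sqrt n$. This matches part 2 of Corollary \ref{cor:phase} when $d=o(\delta)$. The constant $\Gamma$ may be arbitrarily large; it affects only the size of $t$.

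For $\Sigma=I$ we have $\Gamma=1$, and the tuning is explicit.
\begin{enumerate}
\item For the $\ell_1$ norm with $s<p$, take $\lambda=\sqrt{2\log(p/s)}$. Then $w(\lambda)^2\le s(1+\lambda^2)+pe^{-\lambda^2/2}=2s\log(ep/s)$. The estimator is sign consistent if
\[
n\ge(2+\kappa)s\log(ep/s)+C_\kappa\log p\qquad\text{and}\qquad\min_{j:\,\ts_j\ne0}|\ts_j|\ge C_\kappa\sigma\sqrt{\frac{\log p}{n}}.
\]
For $s\le p/2$, no method tolerates a signal of smaller order \citep{W09b}. When $s$ is a small fixed fraction of $p$, this needs fewer than $p$ samples. The lasso, and every loss in Proposition \ref{prop:blind}, needs order $p\log p$.
\item For the nuclear norm on $\R^{p_1\times p_2}$, take $\lambda=\sqrt{p_1}+\sqrt{p_2}$. Then $w(\lambda)^2\le s(p_1+p_2)+s\lambda^2+2\min(p_1,p_2)\le(3s+1)(p_1+p_2)$. Rank consistency holds if $n\ge((3+\kappa)s+C_\kappa)(p_1+p_2)$ and the smallest nonzero singular value exceeds $C_\kappa\sigma\sqrt{(p_1+p_2)/n}$. The fixed-design bound of \citet{LST15} assumes irrepresentability and is larger by a factor of the rank.
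\end{enumerate}

\section{Sparse regression with fixed designs}\label{sec:fixed}

\subsection{Background and problem setup}

On a fixed design, the bias of the lasso can concentrate on one coordinate. Suppose that, after normalization, an inactive column has inner product $1/(2\sqrt s)$ with each of $s$ orthonormal columns that have large positive coefficients. The lasso then gives it a coefficient of order $\lambda\sqrt s$. At the usual $\lambda$, thresholding therefore needs signals of size $\sigma\sqrt{s\log p/n}$. Nonconvex penalties remove the factor $\sqrt s$. We show that a convex loss does too.

Let $y=X\ts+\epsilon$ with $\epsilon\sim N(0,\sigma^2I)$, where $\sigma>0$ is known, $p\ge2$, and $\ts$ has at most $s$ nonzero entries for a known $s\ge1$. Put $A=X/\sqrt n$, with columns $a_j$.

\begin{assumption}[Sparse eigenvalues]\label{as:se}
For some $m\in(0,1]$ and some integer $k\ge10^5s/m$, every $\Delta$ with at most $k$ nonzero entries satisfies $m\norm{\Delta}^2\le\norm{A\Delta}^2\le\norm{\Delta}^2$.
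\end{assumption}

The upper bound fixes the scale of $X$, and $m$ is arbitrary. We have not tried to optimize the constants. Set
\[
\lambda=32\sigma\sqrt{\frac{\log p}{n}},\qquad\xi=\frac\lambda m,\qquad\mu=11\xi,\qquad t=48\xi.
\]

The loss is built from fractional guesses of the sign pattern. A guess $\pi$ assigns to each coordinate $j$ a probability vector $(\pi_{ji})_i$ on the labels $i\in\{0,\pm1,\pm2\}$. Let $\Pi$ be the polytope of guesses with $\sum_j(1-\pi_{j0})\le s$. For $b\in\R^p$, define an array $h(b)$ by $h_{j0}(b)=|b_j|/4$ and $h_{ji}(b)=ib_j$ for $i\ne0$. Each guess determines a weighted lasso problem, with value
\begin{align}
V_r(\pi)&=\inf_b\Bigl\{\frac{\norm{r-Ab}^2}{2\lambda}+\ip{\pi}{h(b)}\Bigr\}\label{eq:V}\\
&=\max_v\Bigl\{\ip{r}{v}-\frac\lambda2\norm{v}^2\ \Big|\ \Bigl|\ip{a_j}{v}-\sum_ii\pi_{ji}\Bigr|\le\frac{\pi_{j0}}4\text{ for all }j\Bigr\}.\label{eq:Vdual}
\end{align}
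The second line is the Fenchel dual of the first. Call $e\in\R^n$ \emph{good} if $\norm{A^Te}_\infty\le\lambda/16$.

\begin{lemma}\label{lem:lasso}
For good $e$ and $\pi\in\Pi$, problem \eqref{eq:V} with $r=e$ has exactly one minimizer $b(e,\pi)$ with at most $k/2$ nonzero entries. For good $e,e'$ and $\pi,\pi'\in\Pi$,
\begin{gather}
\norm{b(e,\pi)-b(e',\pi)}\le\norm{e-e'}/\sqrt m,\label{eq:lip}\\
-\mu\norm{\pi'-\pi}^2\le V_e(\pi')-V_e(\pi)-\ip{\pi'-\pi}{h(b(e,\pi))}\le0.\label{eq:smooth}
\end{gather}
\end{lemma}

Since $0$ is good, \eqref{eq:Vdual} is feasible for every $\pi\in\Pi$. So $V_r(\pi)$ is finite for all $r$.

Draw a simulated noise vector $e'\sim N(0,\sigma^2I/n)$, independently of the data, and define
\begin{equation}\label{eq:L}
L(r)=\sup_{\pi\in\Pi}H_r(\pi),\qquad H_r(\pi)=V_r(\pi)-V_{e'}(\pi)-\mu\norm{\pi}^2-t\sum_{j,i}i^2\pi_{ji}.
\end{equation}
The bias of the lasso enters through the slope of $V_r$ in $\pi$, and subtracting $V_{e'}$ cancels it. The function $L$ does not depend on $y$, and it is convex because each $V_r(\pi)$ is convex in $r$. The estimator is
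\begin{equation}\label{eq:fest}
\operatorname*{minimize}_\theta\ L\Bigl(\frac{y-X\theta}{\sqrt n}\Bigr)+\norm{\theta}_1.
\end{equation}

The loss is also tractable. When $e'$ is good, \eqref{eq:smooth} shows that $V_{e'}+\mu\norm{\cdot}^2$ has a supporting affine function at every point of $\Pi$, so it is convex. By \eqref{eq:Vdual}, $L(r)$ is then the maximum of a jointly concave function of $(v,\pi)$ under $O(p)$ linear constraints. That function and a supergradient are evaluated by solving one weighted lasso.

\subsection{Sign consistency at the optimal signal strength}

\begin{theorem}\label{thm:fixed}
Suppose Assumption \ref{as:se} holds, and every nonzero entry of $\ts$ exceeds
\[
4t=\frac{6144\,\sigma}{m}\sqrt{\frac{\log p}{n}}
\]
in absolute value. With probability at least $1-3/p$, $e'$ is good, \eqref{eq:fest} has a solution, and every solution $\hth$ is
\begin{enumerate}
\item consistent: $\norm{\hth-\ts}_\infty\le4t$,
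\item sign consistent: $\sign(\hth)=\sign(\ts)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S$ be the support of $\ts$, let $z=\sign(\ts)$, and let $e=\epsilon/\sqrt n$. Let $\pi^\star\in\Pi$ put all the mass of coordinate $j$ on the label $z_j$. There are three steps.
\begin{enumerate}
\item Show that the real and the simulated noise produce nearly the same bias.
\item Show that $\pi^\star$ attains the supremum in \eqref{eq:L} at the residual of $\theta^0=\ts-2tz$.
\item Deduce that $\theta^0$ is a solution, and that all solutions are close to it.
\end{enumerate}

\emph{Step 1.} Since $\norm{a_j}\le1$, each of $e$ and $e'$ is good with probability at least $1-1/p$. By \eqref{eq:lip}, the function $b_j(\cdot,\pi^\star)$ extends from the good vectors to an $m^{-1/2}$-Lipschitz function $f_j$ on $\R^n$. The difference $f_j(e)-f_j(e')$ has mean zero, because $e$ and $e'$ have the same law. By Gaussian concentration, it exceeds $\xi$ in absolute value with probability at most $2\exp(-mn\xi^2/(4\sigma^2))\le2p^{-256}$. So with probability at least $1-3/p$, both vectors are good and
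\begin{equation}\label{eq:bias}
\norm{b-b'}_\infty\le\xi,\qquad\text{where }b=b(e,\pi^\star),\quad b'=b(e',\pi^\star).
\end{equation}
We work on this event.

\emph{Step 2.} Let $w$ be supported on $S$, and let $\pi_{j0}=0$ for all $j\in S$. Then the penalty in \eqref{eq:V} is linear on the coordinates in $S$. Translating the variable by $w$ gives
\begin{equation}\label{eq:shift}
V_{e+Aw}(\pi)=V_e(\pi)+\sum_{j\in S}\sum_ii\pi_{ji}w_j.
\end{equation}
The normalized residual of $\theta^0$ is $r^0=e+2tAz$. The same translation shows that $b+2tz$ attains $V_{r^0}(\pi^\star)$. Using this point in \eqref{eq:V} for another $\pi$, we get
\[
V_{r^0}(\pi)\le V_{r^0}(\pi^\star)+\ip{\pi-\pi^\star}{h(b+2tz)}.
\]
Together with the lower bound in \eqref{eq:smooth} for $V_{e'}$, this gives $H_{r^0}(\pi)-H_{r^0}(\pi^\star)\le\ip{\pi-\pi^\star}{q}$, where
\[
q_{ji}=h_{ji}(b+2tz)-h_{ji}(b')-2\mu\pi^\star_{ji}-ti^2.
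\]
It is enough to check that $i=z_j$ maximizes $q_{ji}$ for each $j$. We use \eqref{eq:bias}. If $z_j=1$, then
\[
q_{j,1}\ge t-\xi-2\mu=25\xi,\qquad q_{j,0}\le\frac{2t+\xi}{4}<25\xi,\qquad q_{j,2}\le2\xi,
\]
and $q_{j,-1}$ and $q_{j,-2}$ are negative. The case $z_j=-1$ is symmetric. If $z_j=0$, then $q_{j0}\ge-\xi/4-2\mu>-23\xi$, while $q_{ji}\le2\xi-t=-46\xi$ for $i\ne0$. Hence $L(r^0)=H_{r^0}(\pi^\star)$.

\emph{Step 3.} Let $v$ attain the maximum in \eqref{eq:Vdual} for $V_{r^0}(\pi^\star)$, and let $u=A^Tv$. Then $u_j=z_j$ on $S$, and $|u_j|\le\frac14$ off $S$. For any $\theta$, with normalized residual $r$,
\begin{equation}\label{eq:subgrad}
L(r)\ge H_r(\pi^\star)\ge L(r^0)+\ip{u}{\theta^0-\theta}.
\end{equation}
Since $\sign(\theta^0)=z$, we have $\ip{u}{\theta^0}=\norm{\theta^0}_1$. The objective at $\theta$ therefore exceeds the objective at $\theta^0$ by at least $\norm{\theta}_1-\ip{u}{\theta}\ge0$. So $\theta^0$ is a solution. Moreover, every solution $\hth$ is supported on $S$ and gives equality in \eqref{eq:subgrad}. In particular, $\pi^\star$ maximizes $H_{e+Aw}$ over $\Pi$, where $w=\ts-\hth$.

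Fix $j\in S$, and move a small mass in $\pi^\star$ from the label $z_j$ to a label $i\in\{2z_j,-z_j\}$. The new guess lies in $\Pi$. By \eqref{eq:shift} and \eqref{eq:smooth}, the first-order condition is
\[
(i-z_j)(w_j+b_j-b_j')+2\mu-t(i^2-1)\le0.
\]
The two choices of $i$ give $0\le z_j(w_j+b_j-b'_j)\le3t$. Hence $|w_j|\le3t+\xi\le4t$, and both claims follow.
\end{proof}

\section{Conclusion}

Irrepresentability is a limitation of the usual losses, and convex regularization as such is not subject to it. Once the loss may be adapted to the penalty and the design, a convex M-estimator can select essentially every model that the penalty identifies from noiseless data, and no others. For sparse regression it does so at the optimal signal strength.

The results have limits. Theorem \ref{thm:main} does not track how its constants depend on the dimension, and the best signal strength for a general penalty remains open. The sharp tuning in Theorem \ref{thm:gauss} uses the ranks of $\ts$ when $\Sigma=I$, and the face $F$ in general. Theorem \ref{thm:fixed} needs a simulated copy of the noise, and we do not know whether a tractable convex loss achieves the same when the noise distribution is unknown.

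\appendix

\section{Proofs of lemmas in Section \ref{sec:smoothing}}

\begin{proof}[Proof of Lemma \ref{lem:split}]
Let $u=u(\beta)$ and $z_0=\lambda\nabla\Phi_\alpha(u)\in U$. Optimality in \eqref{eq:rhotilde} says that $\ip{\beta-z_0}{u'-u}\le0$ for all $u'\in K$. This is the statement $u\in\partial\rho(\cT(\beta))$. For any $z\in U$,
\[
\rho(\beta-z)+\psi(z)\ge\ip{u}{\beta-z}+\ip{u}{z}-\lambda\Phi_\alpha(u)=\tilde\rho(\beta).
\]
Equality holds at $z_0$. It holds nowhere else, since it requires $u$ to attain the supremum that defines $\psi(z)$. Consequently the minimizers of
\[
\Psi(\theta,z)=\ell(\theta+z)+\lambda\psi(z)+\lambda\rho(\theta)
\]
are the pairs $(\cT(\beta),\beta-\cT(\beta))$ with $\beta\in B$. The objective of \eqref{eq:est} is $\inf_z\Psi(\theta,z)$, so the points of $\cT(B)$ are solutions.

Conversely, let $\hth$ be a solution, and let $\Psi(\hth,z_k)\to\min\Psi$. The closed convex function $\ell+\lambda\tilde\rho$ has bounded sublevel sets, because $B$ is nonempty and bounded. So the $z_k$ are bounded. Any limit point $z$ has $\Psi(\hth,z)=\min\Psi$, and thus $\hth\in\cT(B)$.
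\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:face}]
Let $K$ contain the ball of radius $r_K$ about $0$ in $U$. For $u\in K$, it contains the ball of radius $\alpha r_K$ about $(1-\alpha)u$. So \eqref{eq:b1} gives part 1 with $C_0=\nu/r_K$.

For part 2, choose $\kappa>0$ such that $u+\kappa(u-u')\in F$ for all $u\in F'$ and $u'\in F$. By convexity and \eqref{eq:b1},
\begin{equation}\label{eq:slope}
\Phi_\alpha(u)-\Phi_\alpha(u')\le\ip{\nabla\Phi_\alpha(u)}{u-u'}\le\nu/\kappa.
\end{equation}

Suppose part 3 fails. Then there are $\alpha_k\to0$ and $u_k\in F$ such that $\Phi_{\alpha_k}(u_k)\le\Phi_{\alpha_k}(u_0)+R$ and $u_k\to\bar u\in F\setminus\relint F$. Fix $a>1$. The point $u_0+a(\bar u-u_0)$ is in the affine hull of $F$ but not in $F$, so it is not in $K$. Since $K$ is closed, $(1-\alpha_k)(u_0+a(u_k-u_0))\notin K$ for large $k$. Now \eqref{eq:b2}, and \eqref{eq:slope} with $F'=\{u_0\}$, give
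\[
R\ge-\frac\nu\kappa+\log\frac{a}{a-1}-1.
\]
This is false for $a$ close to $1$.
\end{proof}

\section{Proofs of lemmas in Section \ref{sec:gauss}}

Let $G=[X\Sigma^{-1/2},\ \epsilon/\sigma]$, a matrix of independent standard Gaussians. For $\Delta=\beta-\ts$ we have $X\beta-y=G(\Sigma^{1/2}\Delta,-\sigma)$.

\begin{proof}[Proof of Lemma \ref{lem:value}]
Let $D=\Sigma^{-1/2}\partial f(\ts)=\lambda\Sigma^{-1/2}(F+\tau\nabla\rho_t(\ts))$. We have $\norm{\nabla\rho_t(\ts)}\le\sqrt s$. The eigenvalues of $\Sigma^{-1}$ are at most $\Gamma$, since $\Gamma$ is an induced norm of $\Sigma^{-1}$. Hence $\E\dist(g,D)\le w(\lambda)+\tau\lambda\sqrt{\Gamma s}$.

For a unit vector $(a,a_0)$ and any $(g,g_0)$,
\[
\ip{g}{a}+g_0a_0+h_D(a)\ge-\dist(-g,D)-|g_0|.
\]
By Lemma \ref{lem:gordon}, with probability at least $1-e^{-x^2/2}$, all unit vectors $(a,a_0)$ satisfy
\[
\norm{G(a,a_0)}+h_D(a)\ge\sqrt{n-1}-w(\lambda)-\tau\lambda\sqrt{\Gamma s}-1-x\ge\eta+x.
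\]
By convexity, $f(\beta)-f(\ts)\ge h_D(\Sigma^{1/2}\Delta)$. By homogeneity, $O(\beta)\ge(\eta+x)\norm{(\Sigma^{1/2}\Delta,-\sigma)}\ge\sigma(\eta+x)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:direction}]
Let $b>0$ be the claimed bound, and let $\beta$ minimize $O$ on the hyperplane $\ip{a}{\beta-\ts}=b$. There are a subgradient $v$ of $\norm{\cdot}$ at $y-X\beta$, a vector $u\in\partial f(\beta)$ and a scalar $\gamma$ such that
\begin{equation}\label{eq:kkt}
X^Tv=u+\gamma a.
\end{equation}
Put $\zeta=(\Sigma^{-1/2}a,\,b/\sigma)$. On the hyperplane, $(\Sigma^{1/2}\Delta,-\sigma)$ is orthogonal to $\zeta$. So the restricted problem, and the condition $X^Tv-u\in\linspan(a)$, involve $G$ only through its restriction to $\zeta^\perp$. We choose $(\beta,v,u)$ as a measurable function of that restriction. Then $v$ is independent of $G\zeta$. Since $\norm{v}\le1$, the event $\ip{v}{G\zeta}\ge x\norm{\zeta}$ has probability at most $e^{-x^2/2}$. We show that this event occurs whenever the conclusion fails.

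Suppose that $\min O\ge\sigma(\eta+x)$, and that some minimizer has $\ip{a}{\hb-\ts}>b$. By \eqref{eq:kkt}, $-\gamma a\in\partial O(\beta)$. Hence $0\ge O(\hb)-O(\beta)\ge-\gamma\ip{a}{\hb-\beta}$, and so $\gamma\ge0$. Using \eqref{eq:kkt} and the convexity of $f$,
\[
\ip{v}{\epsilon}=\norm{y-X\beta}+\ip{u}{\beta-\ts}+\gamma b\ge O(\beta)\ge\sigma(\eta+x).
\]
Since $G\zeta=X\Sigma^{-1}a+b\epsilon/\sigma^2$, it follows that
\begin{align*}
\ip{v}{G\zeta}&=\ip{u}{\Sigma^{-1}a}+\gamma\norm{\Sigma^{-1/2}a}^2+\frac{b}{\sigma^2}\ip{v}{\epsilon}\\
&\ge-2\lambda\rho(\Sigma^{-1}a)+\frac{b(\eta+x)}{\sigma}=x\Bigl(\norm{\Sigma^{-1/2}a}+\frac b\sigma\Bigr)\ge x\norm{\zeta}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tuning}]
The random function $\phi(\lambda)=\dist(g,\lambda\Sigma^{-1/2}F)$ is convex on $[0,\infty)$ and has mean $w(\lambda)$. Its minimum is the distance from $g$ to the polar of $\Sigma^{1/2}\cC$, which has second moment $\delta$. By Gaussian concentration, $\min\phi\le\sqrt\delta+1$ with probability at least $1-e^{-1/2}>0.39$.

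Every $u\in F$ has $\norm{u}\ge\sqrt s$. By Jensen's inequality, $w(\lambda)\ge\lambda\sqrt s/\norm{\Sigma}_{\rm op}^{1/2}$. This reduces the second claim to the first, and shows that $w$ attains its minimum $w_0$ at some $\lambda_0\ge0$.

Choose $\lambda_-\le\lambda_0<\lambda_+$ with $w(\lambda_\pm)=w_0+6$, taking $\lambda_-=0$ if there is no such point on the left. With probability at least $1-10e^{-9/2}>0.88$, we have $|\phi-w|\le3$ at these three points and at the midpoints of the two intervals between them. On this event $\phi\le w_0+9$ on both intervals. Reflecting about the midpoints and using convexity gives $\phi\ge2(w_0-3)-(w_0+9)=w_0-15$ there. Also $\phi(\lambda_+)\ge w_0+3\ge\phi(\lambda_0)$, so $\phi$ is nondecreasing beyond $\lambda_+$. The same argument applies to the left of $\lambda_-$ if $\lambda_->0$. So $\min\phi\ge w_0-15$.

The two events intersect, and hence $w_0\le\sqrt\delta+16$. If $\lambda_0=0$, we use a slightly larger $\lambda$.
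\end{proof}

\section{Proof of the lemma in Section \ref{sec:fixed}}

\begin{proof}[Proof of Lemma \ref{lem:lasso}]
Write $\ip{\pi}{h(b)}=\sum_jP_j(b_j)$. Each $P_j$ is convex and positively homogeneous, and $|P_j(x)|\le2|x|$. The set $T=\{j\mid\pi_{j0}<19/20\}$ has at most $20s$ elements. For $j\notin T$ we have $P_j(x)\ge(\frac{19}{80}-\frac1{10})|x|\ge|x|/8$.

Call a set of coordinates \emph{admissible} if it contains $T$ and has at most $k$ elements. On such a set the objective is strongly convex. Let $b$ be its minimizer there. The derivative of the objective along the ray through $b$ vanishes, so
\[
\frac{\norm{Ab}^2}{\lambda}=\sum_j\Bigl(\frac{\ip{a_j}{e}b_j}{\lambda}-P_j(b_j)\Bigr)\le3\norm{b_T}_1\le3\sqrt{\frac{20s}{m}}\,\norm{Ab}.
\]
Thus $\norm{Ab}^2\le180\lambda^2s/m$. Let $N$ be the part of the support of $b$ outside $T$. For $j\in N$, stationarity gives $|\ip{a_j}{e-Ab}|\ge\lambda/8$, so $|\ip{a_j}{Ab}|\ge\lambda/16$. Therefore
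\[
|N|\lambda^2/256\le\norm{A_N^TAb}^2\le\norm{Ab}^2,
\]
and $|N\cup T|\le46100\,s/m\le k/2-1$.

Now take an admissible set on which the minimum is smallest, with minimizer $b$. For every $j$, the set $N\cup T\cup\{j\}$ is admissible, so $b$ is optimal in the coordinate $j$. The objective is a smooth convex function plus a separable convex function. Hence $b$ is a global minimizer.

Let $b$ and $b'$ be minimizers for $(e,\pi)$ and $(e',\pi')$, each with at most $k/2$ nonzero entries, and let $\Delta=b'-b$. Each objective increases by at least $\norm{A\Delta}^2/(2\lambda)$ when its own minimizer is replaced by the other one. Adding the two inequalities gives
\[
\norm{A\Delta}^2\le\ip{e'-e}{A\Delta}+\lambda\ip{\pi-\pi'}{h(b')-h(b)}.
\]
We also have $m\norm{\Delta}^2\le\norm{A\Delta}^2$ and $\norm{h(b')-h(b)}\le\sqrt{11}\norm{\Delta}$. Taking $\pi=\pi'$ proves \eqref{eq:lip} and uniqueness. Taking $e=e'$ gives $\norm{\Delta}\le\sqrt{11}\lambda\norm{\pi-\pi'}/m$, and so $\norm{h(b')-h(b)}\le\mu\norm{\pi-\pi'}$. Finally, for $e=e'$, evaluating each objective at the other minimizer gives
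\[
\ip{\pi'-\pi}{h(b')}\le V_e(\pi')-V_e(\pi)\le\ip{\pi'-\pi}{h(b)},
\]
which implies \eqref{eq:smooth}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Amelunxen et~al.(2014)]{ALMT14}
D. Amelunxen, M. Lotz, M. B. McCoy and J. A. Tropp (2014). Living on the edge: phase transitions in convex programs with random data. \emph{Inf. Inference} 3.

\bibitem[Bach(2008)]{B08}
F. Bach (2008). Consistency of trace norm minimization. \emph{J. Mach. Learn. Res.} 9.

\bibitem[Bellec and Zhang(2023)]{BZ23}
P. C. Bellec and C.-H. Zhang (2023). Debiasing convex regularized estimators and interval estimation in linear models. \emph{Ann. Statist.} 51.

\bibitem[Chernozhukov et~al.(2017)]{CHL17}
V. Chernozhukov, C. Hansen and Y. Liao (2017). A lava attack on the recovery of sums of dense and sparse signals. \emph{Ann. Statist.} 45.

\bibitem[Drusvyatskiy and Lewis(2014)]{DL14}
D. Drusvyatskiy and A. S. Lewis (2014). Optimality, identifiability, and sensitivity. \emph{Math. Program.} 147.

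\bibitem[Fadili et~al.(2019)]{FGMP19}
J. Fadili, G. Garrigos, J. Malick and G. Peyr\'e (2019). Model consistency for learning with mirror-stratifiable regularizers. \emph{AISTATS}. arXiv:1803.08381.

\bibitem[Foygel and Mackey(2014)]{FM14}
R. Foygel and L. Mackey (2014). Corrupted sensing: novel guarantees for separating structured signals. \emph{IEEE Trans. Inform. Theory} 60.

\bibitem[Gordon(1988)]{G88}
Y. Gordon (1988). On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. \emph{Lecture Notes in Math.} 1317.

\bibitem[Graczyk et~al.(2023)]{GSST23}
P. Graczyk, U. Schneider, T. Skalski and P. Tardivel (2023). A unified framework for pattern recovery in penalized and thresholded estimation and its geometry. arXiv:2307.10158.

\bibitem[G\"uler and Ye(1993)]{GY93}
O. G\"uler and Y. Ye (1993). Convergence behavior of interior-point algorithms. \emph{Math. Program.} 60.

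\bibitem[Hare and Lewis(2004)]{HL04}
W. L. Hare and A. S. Lewis (2004). Identifying active constraints via partial smoothness and prox-regularity. \emph{J. Convex Anal.} 11.

\bibitem[Jia and Rohe(2012)]{JR15}
J. Jia and K. Rohe (2012). Preconditioning to comply with the irrepresentable condition. arXiv:1208.5584.

\bibitem[Lee et~al.(2015)]{LST15}
J. D. Lee, Y. Sun and J. E. Taylor (2015). On model selection consistency of regularized M-estimators. \emph{Electron. J. Stat.} 9. arXiv:1305.7477.

\bibitem[Loh and Wainwright(2017)]{LW17}
P.-L. Loh and M. J. Wainwright (2017). Support recovery without incoherence: a case for nonconvex regularization. \emph{Ann. Statist.} 45. arXiv:1412.5632.

\bibitem[Meinshausen(2008)]{M08}
N. Meinshausen (2008). A note on the Lasso for Gaussian graphical model selection. \emph{Statist. Probab. Lett.} 78.

\bibitem[Meinshausen and Yu(2009)]{MY09}
N. Meinshausen and B. Yu (2009). Lasso-type recovery of sparse representations for high-dimensional data. \emph{Ann. Statist.} 37.

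\bibitem[Nesterov and Nemirovskii(1994)]{NN94}
Y. Nesterov and A. Nemirovskii (1994). \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM.

\bibitem[Oymak et~al.(2013)]{OTH13}
S. Oymak, C. Thrampoulidis and B. Hassibi (2013). The squared-error of generalized LASSO: a precise analysis. \emph{Allerton Conference}.

\bibitem[Selesnick(2017)]{S17}
I. Selesnick (2017). Sparse regularization via convex analysis. \emph{IEEE Trans. Signal Process.} 65.

\bibitem[Tardivel and Bogdan(2022)]{TB22}
P. Tardivel and M. Bogdan (2022). On the sign recovery by least absolute shrinkage and selection operator, thresholded least absolute shrinkage and selection operator, and thresholded basis pursuit denoising. \emph{Scand. J. Stat.} 49.

\bibitem[Vaiter et~al.(2018)]{VPF18}
S. Vaiter, G. Peyr\'e and J. Fadili (2018). Model consistency of partly smooth regularizers. \emph{IEEE Trans. Inform. Theory} 64. arXiv:1405.1004.

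\bibitem[Wainwright(2009a)]{W09a}
M. J. Wainwright (2009a). Sharp thresholds for high-dimensional and noisy sparsity recovery using $\ell_1$-constrained quadratic programming (Lasso). \emph{IEEE Trans. Inform. Theory} 55.

\bibitem[Wainwright(2009b)]{W09b}
M. J. Wainwright (2009b). Information-theoretic limits on sparsity recovery in the high-dimensional and noisy setting. \emph{IEEE Trans. Inform. Theory} 55.

\bibitem[Zhang(2010)]{Z10}
C.-H. Zhang (2010). Nearly unbiased variable selection under minimax concave penalty. \emph{Ann. Statist.} 38.

\bibitem[Zhang(2013)]{Z13}
T. Zhang (2013). Multi-stage convex relaxation for feature selection. \emph{Bernoulli} 19.

\bibitem[Zhao and Yu(2006)]{ZY06}
P. Zhao and B. Yu (2006). On model selection consistency of Lasso. \emph{J. Mach. Learn. Res.} 7.

\end{thebibliography}

\end{document}
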